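# Stochastic flows with BV drift and $H^1$ Stratonovich noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** X. Zhang constructed almost everywhere flows for degenerate Stratonovich equations with drift in $W^{1,1}_{loc}$ and noise coefficients in $W^{2,2}_{loc}$. We prove strong existence, pathwise uniqueness and stability for drift in $BV_{loc}$ and noise coefficients in $W^{1,2}_{loc}$. The Itô–Stratonovich correction then need not have any derivative. The noise regularity is sharp: uniqueness fails for divergence-free fields in $W^{1,p}_{loc}$, for every $p<2$. The main tool is a multiscale entropy estimate for the joint law of two solutions.

## 1. Introduction

Let $W$ be an $m$-dimensional Brownian motion for a filtration satisfying the usual conditions. Let $b,\sigma_1,\dots,\sigma_m$ be Borel vector fields on $[0,T]\times\mathbb R^d$, and put $V_k=\sigma_k\cdot\nabla$. For $\kappa\in\{0,1\}$ consider
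$$dX_t=\bar b(t,X_t)\,dt+\sum_k\sigma_k(t,X_t)\,dW^k_t,\qquad \bar b=b+\frac\kappa2\sum_kV_k\sigma_k. \tag{1.1}$$
The main case is $\kappa=1$, the Stratonovich equation $dX=b\,dt+\sigma\circ dW$. The case $\kappa=0$ is the Itô equation. No ellipticity is assumed. We write $L$ for the generator, so that in distributions
$$L^*1=-\operatorname{div}\big(b-P(\sigma,\nabla\sigma)\big),\qquad P(\sigma,\nabla\sigma)=\frac12\sum_k\big(\sigma_k\operatorname{div}\sigma_k+(1-\kappa)V_k\sigma_k\big).$$

### Previous results

For $\sigma=0$ the theory is due to DiPerna and Lions [DL] for Sobolev drift, and to Ambrosio [Am] for BV drift. Crippa and De Lellis [CD] made the Sobolev theory quantitative. For degenerate noise, the strongest relevant results I know are the following.

* **Stratonovich equations.** Zhang [Z, Theorem 2.2] assumes $b\in W^{1,1}_{loc}$ and $\sigma\in W^{2,2}_{loc}$, with $(|b|+|\nabla\sigma|)/(1+|x|)$ and $\sigma$ bounded outside a ball. He also requires $[\operatorname{div}b]^-$, $\operatorname{div}\sigma$ and $\sup_{|z|\le\varepsilon}|\sigma(\cdot-z)||\nabla\operatorname{div}\sigma|$ to be bounded. He obtains a unique flow satisfying
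$$\mathbb E\int\varphi(X_t(x))\,dx\le K\int\varphi\,dx\qquad(\varphi\ge0). \tag{1.2}$$
* **BV drift.** Flows are known for constant $\sigma$ (Zhang [Z0]) and for $\sigma\in C_b^{3+\delta}$ (Li and Luo [LiL]).
* **Itô equations.** Flows with Sobolev coefficients were constructed in [Z0], [FLT] and [Z, Theorem 2.4]. Champagnat and Jabin [CJ] and Grube [Gr] prove pathwise uniqueness among solutions with bounded densities for $b\in L^1_tW^{1,1}$ and $\sigma\in L^2_tW^{1,2}$, the latter under local assumptions. See [LM] for other classes of drifts. Applied to a Stratonovich equation, these results require regularity of $\sum_kV_k\sigma_k$.
* **Fokker–Planck equations.** Le Bris and Lions [LL] treat $\sigma\in W^{1,2}$, and Luo [Lu] adds BV drift. These results concern one-point densities $u$ with $V_ku\in L^2$, and are not pathwise statements.

### New results

Our regularity assumption is
$$b\in L^1(0,T;BV_{loc}),\qquad \operatorname{div}b_t\in L^1_{loc}\ \text{ for a.e. }t,\qquad \sigma\in L^2(0,T;H^1_{loc}). \tag{R}$$

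**Definition.** A solution $X$ of (1.1) is *regular* if for every $\delta>0$ there are an event $A$ and a constant $K$ such that
$$\mathbb P(A)\ge1-\delta,\qquad \mathbb P(A\cap\{X_t\in E\})\le K|E|\quad\text{for all }t\le T\text{ and Borel }E. \tag{1.3}$$
A *regular flow* is a regular solution with $X_0(x,\omega)=x$ on the product of $(\mathbb R^d,\mu)$ with Wiener space. Here $\mu$ is any probability measure equivalent to Lebesgue measure.

A regular flow is thus a measurable family $X_t(x)$ of strong solutions, defined for a.e. $x$. Regularity is preserved by absolutely continuous changes of the initial law: intersect $A$ with an event on which the Radon–Nikodym derivative is bounded. So the choice of $\mu$ is irrelevant, and a regular flow gives a regular strong solution for every absolutely continuous initial law. Solutions with locally bounded densities, uniformly in $t$, are regular. In particular, flows satisfying (1.2) are regular.

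For existence we assume that, for some $R_0$ and some $\alpha\in L^1(0,T)$ with $\alpha\ge1$,
$$|b(t,x)|\le\alpha(t)|x|,\qquad|\sigma(t,x)|^2\le\alpha(t)|x|^2\qquad(|x|\ge R_0). \tag{G}$$
We also assume that there are $r_0>0$ and $U\in C^\infty(\mathbb R^d)$ with $\int e^{-U}=1$ such that
$$\operatorname*{ess\,sup}_t\int e^{G(t,x)/\alpha(t)}\,(e^{-U})^\sharp(x)\,dx<\infty. \tag{D}$$
Here $f^\sharp(x)=\sup_{B_{r_0}(x)}|f|$ and
$$G=[\operatorname{div}b]^-+|\operatorname{div}\sigma|^2+|b|(\nabla U)^\sharp+\big(|\sigma|(\nabla U)^\sharp\big)^2+(1-\kappa)\big(|\nabla\sigma|^2+|\sigma|^2(\nabla^2U)^\sharp\big).$$

For example, take $U$ constant on $B_{R_0+r_0}$ and equal to $(d+1)\log|x|+\text{const}$ near infinity. Then, for an autonomous Stratonovich equation satisfying (G), it suffices that
$$\int\frac{\exp\big(c[\operatorname{div}b]^-+c|\operatorname{div}\sigma|^2\big)}{(1+|x|)^{d+1}}\,dx<\infty\quad\text{for some }c>0.$$

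**Theorem 1.** Assume (R).

(a) Two regular solutions of (1.1) with the same Brownian motion and the same initial value are indistinguishable.

(b) If (G) and (D) hold, there is a unique regular flow.

(c) Suppose $L_t^*1\le\Lambda(t)$ in distributions for a.e. $t$, where $\Lambda\in L^1(0,T)$. If $X$ is a regular solution and $X_0$ has density at most $K_0$, then $X_t$ has density at most $K_0\exp\int_0^t\Lambda$. In particular, a regular flow satisfies (1.2).

Zhang's Theorem 2.2 is a special case, since his hypotheses imply (R), (G), (D) and an upper bound on $L^*1$. Theorem 1 removes a full derivative from $\sigma$, and it allows BV drift and time dependence. For existence and uniqueness it also drops the conditions on $\nabla\operatorname{div}\sigma$ and on the growth of $\nabla\sigma$. To my knowledge the result is new even for $b=0$ and general Lipschitz divergence-free $\sigma_k$.

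For $\kappa=0$, Theorem 1 gives a unique regular flow under weaker hypotheses than [Z, Theorem 2.4]. The spaces $W^{1,q}$ and $W^{1,2q}$, $q>1$, become $BV$ and $H^1$, and one exponential moment replaces all of them. (Take $-U$ to be a normalized mollification of his weight $\lambda$.) We do not claim the $L^p$ density bounds of that theorem under these weaker hypotheses.

Theorem 1 rests on a stability estimate in which the derivatives of the coefficients need not be close.

**Theorem 2.** Let $K\ge1$ and $\|b\|_{L^1_tBV(\mathbb R^d)}\le K$, with $\operatorname{div}b_t\in L^1$ for a.e. $t$. There is a function $\omega$, depending only on $b,K,d,m,T$, with $\omega(0+)=0$ and the following property.

Let $X^1,X^2$ solve (1.1) with coefficients $(b^1,\sigma^1)$, $(b^2,\sigma^2)$ up to a stopping time $\tau\le T$, with the same $W$ and with $X_0^1=X_0^2$. Suppose that for $i=1,2$, all $t$ and all Borel $E$,
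$$\|b^i\|_{L^1_tBV}+\|\sigma^i\|_{L^2_tH^1}\le K,\qquad \mathbb P(X^i_t\in E,\ t<\tau)\le K|E|.$$
Suppose also that, for some $\varepsilon\in(0,\frac12]$,
$$\|b^1-b\|_{L^1_{t,x}}+\|b^2-b\|_{L^1_{t,x}}+\|\sigma^1-\sigma^2\|_{L^2_{t,x}}\le\varepsilon.$$
Then for every $r>0$,
$$\mathbb P\Big(\sup_{t\le\tau}|X^1_t-X^2_t|\ge r\Big)\le\frac{\omega(\varepsilon)\log(1/\varepsilon)}{\log(1+r^2/\varepsilon^2)}. \tag{1.4}$$
If $\nabla b\in L^1_tL^p$ for some $p\in(1,\infty)$, the numerator can be replaced by a constant.

**Theorem 3 (sharpness).** Let $1\le p<2$, $d=m=2$, $\kappa=1$ and $b=0$. There are autonomous divergence-free fields $\sigma_1,\sigma_2\in W^{1,p}_{loc}$, bounded outside the unit disc, for which (1.1) has two distinct solutions with the same Brownian motion, the same initial value and uniformly bounded densities.

By Sobolev embedding, $H^1$ cannot be replaced by any $H^s$ with $s<1$ either.

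### Method

We use the logarithmic functional of [CD]. In Itô's formula the Stratonovich correction produces a term whose obvious bound is of order $1/\varepsilon$. We integrate this term by parts against the joint law of the two solutions. That law may be singular, so we control the Fisher information of its regularizations at all scales below $\varepsilon$ simultaneously.

Combining entropy and moment bounds goes back to Nash [Na]. The use of dissipation along the $V_k$ is in the spirit of [LL]. For the drift we adapt the anisotropy idea of [Am] and Nguyen [Ng]. The definition of regularity is modelled on [ACF], and Theorem 3 uses the symmetry in Tanaka's example.

## 2. The two-point setting

In Sections 2–4 we assume the hypotheses of Theorem 2, and $C$ depends only on $d,m,T,K$. Put
$$\ell(v)=\log(1+|v|^2/\varepsilon^2).$$
The hypotheses persist when $\tau$ is decreased. By stopping when $|X^1-X^2|$ reaches $r$, it suffices to bound $\mathbb E\,\ell(X^1_\tau-X^2_\tau)$ by the numerator in (1.4). By further stopping and Fatou's lemma, we may assume that $Z=(X^1,X^2)$ stays in a fixed ball before $\tau$. No estimate will depend on that ball.

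For $z=(x,y)\in\mathbb R^{2d}$ set
$$\mathbf b=(b^1(t,x),b^2(t,y)),\qquad\Sigma_k=(\sigma^1_k(t,x),\sigma^2_k(t,y)),\qquad\mathcal V_k=\Sigma_k\cdot\nabla_z .$$
The generator of $Z$ is
$$\mathcal L\phi=\mathbf b\cdot\nabla\phi+\frac12\sum_k\big(\Sigma_k\otimes\Sigma_k:\nabla^2\phi+\kappa\,(\mathcal V_k\Sigma_k)\cdot\nabla\phi\big).$$
Let $\pi_t=\mathbb P(Z_t\in\cdot\,,\ t<\tau)$ and $\pi=\pi_t\,dt$. Let $\pi^h$ be the translate of $\pi$ by $h\in\mathbb R^{2d}$.

Let $\Gamma$ be the set of positive measures on $[0,T]\times\mathbb R^{2d}$ whose $(t,x)$- and $(t,y)$-marginals are at most Lebesgue measure. Thus $\pi^h/K\in\Gamma$. Define
$$[F]_p=\sup_{\lambda\in\Gamma}\|F\|_{L^p(\lambda)}.$$
These seminorms are invariant under translations in $z$ and satisfy Minkowski's integral inequality. Also $[f(t,x)+g(t,y)]_p\le\|f\|_p+\|g\|_p$. Hence
$$[\mathbf b]_1+[\Sigma]_2+[\nabla\Sigma]_2\le C,\qquad[\mathbf b(\cdot+h)-\mathbf b]_1+[\Sigma(\cdot+h)-\Sigma]_2\le C|h|. \tag{2.1}$$
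In particular, the stochastic integrals in Itô's formula up to $\tau$ are martingales whenever the test function has bounded gradient.

For $f\in BV_{loc}$ and Lebesgue points $x,y$ we have the standard estimate
$$|f(x)-f(y)|\le C_d\int_0^{2|x-y|}\frac{|Df|(B_s(x))+|Df|(B_s(y))}{|B_s|}\,ds. \tag{2.2}$$
It follows by summing Poincaré's inequality over dyadic balls centred at $x$ and $y$; compare [Z, Lemma 3.5]. Applying (2.2) and the $L^2$ maximal inequality to $\sigma^1$ gives
$$[Q]_2\le C,\qquad Q:=|\sigma^1(t,x)|+\frac{|\sigma^1(t,x)-\sigma^2(t,y)|}{\varepsilon+|x-y|}. \tag{2.3}$$

For the drift we have
$$D:=1+\sup_h\int\frac{|b^1(t,x)-b^2(t,y)|}{\varepsilon+|x-y|}\,d\pi^h\le C\log(1/\varepsilon). \tag{2.4}$$
Indeed, replacing $b^1,b^2$ by $b$ costs at most $C$, and so does the region $|x-y|>1/2$. In the remaining region, (2.2) gives the bound $C\int_0^1(\varepsilon+s)^{-1}ds$.

If $\nabla b\in L^1_tL^p$ with $p>1$, then $D$ is bounded independently of $\varepsilon$. This follows from (2.2), the $L^p$ maximal inequality, and the $L^1\cap L^\infty$ bound on the marginals of $\pi_t^h$.

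## 3. Integration by parts against the joint law

In this section $\kappa=1$. Call $F=(F_k)_{k\le m}$ *admissible* if $[F]_2+[\nabla F]_2<\infty$ and $F_k=\Sigma_k\cdot\Xi+F_k'$, where

* $\Xi$ and $F'$ are Borel, and belong to $C^1_b(\mathbb R^{2d})$ for a.e. $t$;
* $\Xi$ and $\nabla\Xi$ are bounded uniformly in $t$.

The gradient $\nabla F$ is defined by the product rule. Put
$$\mathcal T(F)=\sum_k\int\mathcal V_kF_k\,d\pi .$$
The obvious bound is $|\mathcal T(F)|\le C[\nabla F]_2$. The following improvement is the key estimate.

**Proposition 4.** For admissible $F$,
$$|\mathcal T(F)|\le C\sqrt D\,\big([F]_2+\varepsilon[\nabla F]_2\big).$$

*Proof.* **Step 1: regularization.** Let
$$\rho(z)=\prod_{i=1}^{2d}\tfrac14(1+|z_i|)e^{-|z_i|},\qquad\rho_\eta=\eta^{-2d}\rho(\cdot/\eta).$$
This is an even $C^2$ probability density with $|\nabla\rho|+|\nabla^2\rho|\le C\rho$. Its Fourier transform is $\prod_i(1+\xi_i^2)^{-2}$. Since
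$$\frac{1+\xi^2}{1+4\xi^2}=\frac14+\frac34\,\frac1{1+4\xi^2},$$
we have $\rho_{2\eta}=\rho_\eta*\nu_\eta$ for a probability measure $\nu_\eta$ with first moment at most $C\eta$.

Put $\eta_j=2^{-j}\varepsilon$ for $j\ge0$, and let $J_j$ be convolution in $z$ with $\rho_{\eta_j}$. In Steps 1–4 we fix $j$ and write $\eta=\eta_j$, $J=J_j$. Define
$$p_t=\rho_\eta*\pi_t,\qquad\gamma(z)=\varepsilon^{-d}e^{-d\,\ell(x-y)},\qquad\psi=\log(1+p/\gamma)\ge0 .$$
The measure $(p+\gamma)\,dz\,dt$ belongs to $C\Gamma$. The functions $p$ and $\nabla p$ decay exponentially, so $\psi$ is bounded. Moreover,
$$\nabla\psi=\frac{\nabla p-p\nabla\log\gamma}{p+\gamma},\qquad|\nabla\psi|\le\frac C\eta. \tag{3.1}$$

Writing $\iint$ for the Lebesgue integral over $[0,T]\times\mathbb R^{2d}$, set
$$q_k(t,w)=\int\Sigma_k(t,z)\cdot\nabla\rho_\eta(w-z)\,\pi_t(dz),\qquad I_j=\iint\frac{|q|^2}{p+\gamma}.$$
Cauchy–Schwarz gives $|q|^2\le C\eta^{-2}p\,\big(\rho_\eta*(|\Sigma|^2\pi_t)\big)$, so $I_j<\infty$.

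Suppose $[F]_2<\infty$ and $F(t,\cdot)$ is uniformly locally integrable for a.e. $t$. Then $J_jF$ is admissible, and Fubini's theorem gives
$$\mathcal T(J_jF)=-\iint q\cdot F,\qquad|\mathcal T(J_jF)|\le C\sqrt{I_j}\,[F]_2. \tag{3.2}$$

**Step 2: the entropy inequality.** For each $w$, Itô's formula gives
$$p_t(w)=p_0(w)+\int_0^t\!\!\int\mathcal L[\rho_\eta(w-\cdot)]\,d\pi_s\,ds-\mathbb E\big[\rho_\eta(w-Z_\tau);\,0<\tau\le t\big].$$
The last expectation is nondecreasing and right-continuous in $t$.

The function $\beta(p)=\int_0^p\log(1+s/\gamma(w))\,ds$ is convex and nondecreasing. Apply the inequality $\beta(p_t)-\beta(p_s)\le\psi_t\,(p_t-p_s)$ along partitions of $[0,T]$. Discard the contribution of the last expectation, which is nonpositive, and let the mesh tend to zero. Integrating in $w$ and using $0\le\beta(p)\le p\psi$, we obtain
$$0\le\int p_0\psi_0\,dz+\int\mathbf b\cdot\nabla J\psi\,d\pi+\frac12\mathcal T(\mathcal VJ\psi). \tag{3.3}$$

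The marginal bound gives $p_0\le C\eta^{-d}$, so $\psi_0\le C(1+j)+d\,\ell(x-y)$. Since $\pi_0$ is carried by the diagonal, $\int p_0\,\ell(x-y)\,dz\le C\eta^2/\varepsilon^2$. Therefore
$$\int p_0\psi_0\,dz\le C(1+j). \tag{3.4}$$

**Step 3: the drift term.** By (2.1) and (3.1),
$$\Big|\int\mathbf b\cdot\nabla J\psi\,d\pi-\iint p\,\mathbf b\cdot\nabla\psi\Big|\le\frac C\eta\int\rho_\eta(h)\,[\mathbf b(\cdot+h)-\mathbf b]_1\,dh\le C.$$
The function $\tilde p=p-\gamma\psi$ satisfies $0\le\tilde p\le p$ and $p\nabla\psi=\nabla\tilde p-\tilde p\,\nabla\log\gamma$.

Both marginals of $p_t$ are at most $K$ at every point. Integration by parts therefore bounds $|\iint\mathbf b\cdot\nabla\tilde p|$ by $K\sum_i\int_0^T|\operatorname{div}b^i_t|(\mathbb R^d)\,dt\le C$. Also $\iint p\,|\mathbf b\cdot\nabla\log\gamma|\le CD$, since $p\,dz\,dt$ is an average of the $\pi^h$. Hence
$$\Big|\int\mathbf b\cdot\nabla J\psi\,d\pi\Big|\le CD. \tag{3.5}$$

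**Step 4: the noise term.** Write $\mathcal VJ\psi=J\mathcal V\psi+R^j$, where
$$R^j_k(z)=\int\rho_\eta(z-w)\,\big(\Sigma_k(z)-\Sigma_k(w)\big)\cdot\nabla\psi(w)\,dw .$$
The function $R^j$ is admissible, with $\Xi=\nabla J\psi$ and $F'=-J\mathcal V\psi$. A derivative of $R^j$ falls either on $\rho_\eta$ or on $\Sigma_k(z)$. So (2.1) and (3.1) give
$$[R^j]_2+\eta_j[\nabla R^j]_2\le C. \tag{3.6}$$

Next, $\mathcal V_kp=q_k+r_k$, where
$$r_k(w)=\int\big(\Sigma_k(w)-\Sigma_k(z)\big)\cdot\nabla\rho_\eta(w-z)\,\pi_t(dz).$$
By Cauchy–Schwarz and (2.1),
$$\iint\frac{|r|^2}{p+\gamma}\le\frac C{\eta^2}\int\rho_\eta(h)\,[\Sigma(\cdot+h)-\Sigma]_2^2\,dh\le C.$$
By (2.3), $\iint p\,|\mathcal V\log\gamma|^2\le C$. Now (3.1) and (3.2) yield
$$\mathcal T(J\mathcal V\psi)=-I_j-\iint\frac{q\cdot(r-p\,\mathcal V\log\gamma)}{p+\gamma}\le-\frac12I_j+C.$$
Combining this with (3.3)–(3.5), we get
$$I_j\le C(j+D)+2|\mathcal T(R^j)|\qquad(j\ge0). \tag{3.7}$$

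**Step 5: closing the estimate across scales.** The obvious bound and (3.6) give $|\mathcal T(R^j)|\le C2^j/\varepsilon$. By (3.7), it follows that
$$S:=\sup_{j\ge0}2^{-j/2}\sqrt{I_j}<\infty.$$
We claim that for every admissible $F$ and every $j$,
$$|\mathcal T(F)|\le CS\,2^{j/2}\big([F]_2+\eta_j[\nabla F]_2\big). \tag{3.8}$$

Mollifying $\sigma^1,\sigma^2$ in the expression $\Sigma_k\cdot\Xi+F'_k$ approximates both $F$ and $\nabla F$ in $[\cdot]_2$. We may therefore assume that $F(t,\cdot)\in C^1_b$ for a.e. $t$. For $n>j$,
$$J_nF=J_jF+\sum_{i=j+1}^nJ_i(F-\nu_{\eta_i}*F),\qquad[F-\nu_{\eta_i}*F]_2\le C\eta_i[\nabla F]_2 .$$
By (3.2),
$$|\mathcal T(J_nF)|\le CS\Big(2^{j/2}[F]_2+\sum_{i>j}2^{i/2}\eta_i[\nabla F]_2\Big).$$
The sequence $\nabla J_nF$ is bounded in $L^2(\pi)$ and converges $\pi$-a.e. to $\nabla F$. It therefore converges weakly in $L^2(\pi)$, and $\mathcal T(J_nF)\to\mathcal T(F)$. This proves (3.8).

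Apply (3.8) to $R^j$ and use (3.6) and (3.7). This gives $S^2\le CD+CS$. Since $S$ is finite, $S\le C\sqrt D$. The proposition is (3.8) with $j=0$. ∎

## 4. The BV drift and the proof of Theorem 2

Fix $\delta\in(0,1)$. Constants $C'$ may also depend on $b$ and $\delta$, but not on $\varepsilon$.

**Lemma 5.** There are finitely many invertible matrices $A_i$ and a smooth partition of unity $(\chi_i)$ on $[0,T]\times\mathbb R^d$ with bounded derivatives, depending only on $b$ and $\delta$, such that
$$\sum_i\int\chi_i(t,x)\frac{|A_i(b(t,x)-b(t,y))|}{\varepsilon+|A_i(x-y)|}\,d\pi\le C\delta\log(1/\varepsilon)+C'.$$

*Proof.* Decompose $Db_t\,dt=\nabla b\,dx\,dt+M\,\mathfrak s$, where $\mathfrak s=|D^sb_t|\,dt$ and $|M|=1$. Alberti's theorem [Al] states that the polar matrix of the singular part of the derivative of a BV map has rank one almost everywhere for that singular part. Since $\operatorname{div}b_t\in L^1$, the matrix $M$ is also trace free. Thus, $\mathfrak s$-a.e., $M=\xi\otimes\zeta$ with orthogonal unit vectors $\xi,\zeta$.

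For $A=\mathrm{Id}-(1-\theta)\,\xi\otimes\xi$ with $\theta>0$, we have $AMA^{-1}=\theta M$. The set of such matrices $M$ is compact. So there are finitely many $A_i$ and a Borel partition $(E_i)$ for which $\sum_i\int_{E_i}|A_iMA_i^{-1}|\,d\mathfrak s\le\delta/2$. Choose compact subsets of the $E_i$ that carry nearly all of $\mathfrak s$, and a smooth partition of unity with $\chi_i=1$ on the $i$-th compact set. We can thus arrange that
$$\sum_i\int\chi_i\,|A_iMA_i^{-1}|\,d\mathfrak s\le\delta .$$
For $N$ large, the measures
$$\lambda_{i,t}=\big(|A_i\nabla b_tA_i^{-1}|-N\big)^+dx+|A_iMA_i^{-1}|\,|D^sb_t|$$
satisfy $\sum_i\iint\chi_i\,d\lambda_{i,t}\,dt\le2\delta$. Moreover $|A_i\,Db_t\,A_i^{-1}|\le N\,dx+\lambda_{i,t}$.

Let $O_{i,s}=A_i^{-1}B_s$. If $|x-y|\le r$ and $s\le2|A_i(x-y)|$, then $\chi_i(t,x)\le\chi_i(t,\cdot)+C'r$ on both $x+O_{i,s}$ and $y+O_{i,s}$. Put $\tilde\lambda_{i,t}=(\chi_i+C'r)\lambda_{i,t}$. Choose $r$ so small that $2\|A_i\|r\le1$ for all $i$ and $\sum_i\int_0^T\tilde\lambda_{i,t}(\mathbb R^d)\,dt\le3\delta$.

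Apply (2.2) to $A_ib(t,A_i^{-1}\cdot)$. On $\{|x-y|\le r\}$, the $i$-th integrand in the lemma is at most
$$C_dN+C_d\int_0^1\frac{\tilde\lambda_{i,t}(x+O_{i,s})+\tilde\lambda_{i,t}(y+O_{i,s})}{|O_{i,s}|}\,\frac{ds}{\varepsilon+s}.$$
The constant $C_d$ does not depend on $A_i$. By the marginal bounds and Fubini's theorem, the sum of the $\pi$-integrals is at most $C'+C\delta\log(1+1/\varepsilon)$. On $\{|x-y|>r\}$ the integrands are at most $C'(|b(t,x)|+|b(t,y)|)$, which contributes $C'$. ∎

*Proof of Theorem 2.* Put
$$\Psi(t,x,v)=\sum_i\chi_i(t,x)\,\ell(A_iv),\qquad\Phi(t,x,y)=\Psi(t,x,x-y).$$
Since $|\ell(A_iv)-\ell(v)|\le C'$ and $\sum_i\chi_i=1$, we have
$$|\Psi-\ell(v)|+|\partial_t\Psi|+|\nabla_x\Psi|+|\nabla_x^2\Psi|\le C',$$
$$|\nabla_v\Psi|+|\nabla_x\nabla_v\Psi|\le\frac{C'}{\varepsilon+|v|},\qquad|\nabla_v^2\Psi|\le\frac{C'}{(\varepsilon+|v|)^2}.$$
As $\Phi(0,Z_0)=0$, Itô's formula gives $\mathbb E\,\Phi(\tau,Z_\tau)=\int(\partial_t+\mathcal L)\Phi\,d\pi$.

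The drift term is $\mathbf b\cdot\nabla\Phi=b^1(x)\cdot\nabla_x\Psi+(b^1(x)-b^2(y))\cdot\nabla_v\Psi$. Replacing $b^1,b^2$ by $b$ costs $C'$ after integration. Since $|w\cdot\nabla_v[\ell(Av)]|\le4|Aw|/(\varepsilon+|Av|)$, Lemma 5 gives
$$\int(\partial_t\Phi+\mathbf b\cdot\nabla\Phi)\,d\pi\le C\delta\log(1/\varepsilon)+C'.$$

If $\kappa=0$, the rest of $\mathcal L\Phi$ is at most $C'Q^2$, whose integral is at most $C'$. If $\kappa=1$, its integral is $\frac12\mathcal T(F)$, where
$$F_k=\mathcal V_k\Phi=\sigma_k^1(x)\cdot\nabla_x\Psi+\big(\sigma^1_k(x)-\sigma_k^2(y)\big)\cdot\nabla_v\Psi .$$
Here $|F|+\varepsilon|\nabla F|\le C'(Q+|\nabla\Sigma|)$. So $F$ is admissible, and Proposition 4 gives $|\mathcal T(F)|\le C'\sqrt D$.

In both cases, (2.4) yields
$$\mathbb E\,\ell(X^1_\tau-X^2_\tau)\le C\delta\log(1/\varepsilon)+C'\sqrt{\log(1/\varepsilon)} .$$
This proves (1.4) with $\omega(\varepsilon)=\inf_\delta\big(C\delta+C'(\log(1/\varepsilon))^{-1/2}\big)$.

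If $\nabla b\in L^1_tL^p$, take $\Psi=\ell(v)$ instead. The same computation gives the bound $CD$, and $D$ is bounded independently of $\varepsilon$. ∎

## 5. Proof of Theorem 1

Let $\vartheta$ be a smooth cutoff with $1_{B_1}\le\vartheta\le1_{B_2}$. Let $\varrho_n$ be standard mollifiers supported in $B_{1/n}$.

### 5.1. Uniqueness

Given (1.3), let $M_t=\mathbb P(A\mid\mathcal F_t)$ and $\tau=T\wedge\inf\{t:M_t<1/2\}$. By Doob's inequality and the adaptedness of $X$,
$$\mathbb P(\tau<T)\le2\delta,\qquad\mathbb P(X_t\in E,\ t<\tau)\le2\,\mathbb E[M_t1_E(X_t)]\le2K|E|. \tag{5.1}$$

For two regular solutions, take the minimum of these stopping times and of the exit times from $B_R$. Up to that time, both solve the equation with coefficients multiplied by $\vartheta(\cdot/(R+1))$. Theorem 2 applies with every $\varepsilon\in(0,\frac12]$, so the solutions agree up to that time. Letting $R\to\infty$ and $\delta\to0$ proves (a).

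### 5.2. Existence

The approximating coefficients used below vanish outside a ball. For each approximation, all the quantities $\|b_t\|_{C^j}+\|\sigma_t\|_{C^j}^2$ are bounded by multiples of one integrable function of $t$. After a deterministic time change they are bounded, and the classical theory [Ku] applies. In particular:

* the equation has a smooth flow;
* Feynman–Kac expectations with smooth data solve the backward equation;
* a smooth positive initial density evolves into a positive solution of the forward equation.

These solutions are jointly continuous, smooth in $x$ and absolutely continuous in $t$.

Let $\mu=e^{-U}dx$, $b^n=\vartheta(\cdot/n)(b*\varrho_n)$ and $\sigma^n=\vartheta(\cdot/n)(\sigma*\varrho_n)$, with $n$ large. Let $X^n$ be the corresponding flows, with initial point distributed according to $\mu$.

**Lemma 6.** For each $\delta>0$ there is $K$ such that every $X^n$ satisfies (1.3) with an event $A_n$ on which $\sup_t|X_t^n|\le K$.

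*Proof.* Constants in this proof are independent of $n$. Define $G^n$ like $G$, using $b^n,\sigma^n$ and replacing each $f^\sharp$ by $|f|$. By (G) and Jensen's inequality, $G^n\le C_1(G*\varrho_n+\alpha)$. Jensen's inequality and (D) then give
$$\int\exp\big(G^n/(C_1\alpha)\big)\,d\mu\le C. \tag{5.2}$$
The approximations satisfy (G) with $C\alpha$ and $R_0+1$. We now omit $n$ from the coefficients and from $X$.

Write $\operatorname{div}_\mu v=\operatorname{div}v-v\cdot\nabla U$, and set
$$f_k=\operatorname{div}_\mu\sigma_k,\qquad \mathsf e=(2-\kappa)f,\qquad c=b-\frac{1-\kappa}2\sum_k(V_k\sigma_k-f_k\sigma_k),\qquad g=\operatorname{div}_\mu c .$$
For smooth $w$ and $a$, integration by parts gives
$$\int w\,La\,d\mu=\int\Big(w\,c\cdot\nabla a-\frac12(Vw+\mathsf ew)\cdot Va\Big)d\mu. \tag{5.3}$$
A direct computation shows that
$$\operatorname{div}_\mu(V_k\sigma_k-f_k\sigma_k)=\operatorname{tr}\big((\nabla\sigma_k)^2\big)+\nabla^2U(\sigma_k,\sigma_k)-f_k^2.$$
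Hence $g^-+|\mathsf e|^2\le CG^n$. Also $|c|\le C(\alpha+G^n)|x|$ for $|x|\ge R_0+1$.

*Entropy bound.* Let $u_t$ be the density of $X_t$ with respect to $\mu$. Then $u_0=1$, and $u=1$ outside a ball. Put $H(t)=\int u\log u\,d\mu\ge0$, so that $H'=\int uL\log u\,d\mu$. By (5.3),
$$H'+\int\Big(ug^++\frac{|Vu|^2}{4u}\Big)d\mu\le C\int uG^n\,d\mu\le C\alpha\,(H+1).$$
The last step uses (5.2) and the inequality $\int u\varphi\,d\mu\le H+\log\int e^\varphi d\mu$. Gronwall's lemma gives
$$\int_0^T\!\!\int\Big(u|g|+uG^n+\frac{|Vu|^2}u\Big)d\mu\,dt\le C. \tag{5.4}$$

*Paths rarely visit the region where $u$ or $|x|$ is large.* For large $N$ let
$$O=\{(t,x):u_t(x)>e^{2N}\ \text{or}\ |x|>e^{2N}\}.$$
This set is relatively open in $[0,T]\times\mathbb R^d$. Choose $0\le\mathsf k\in C_b^\infty$ with $\{\mathsf k>0\}=O$. For $\lambda>0$ put
$$v(t,x)=\mathbb E\exp\Big(-\lambda\int_t^T\mathsf k(s,X_s^{t,x})\,ds\Big),\qquad a=1-v\in[0,1].$$
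Then $a_T=0$, and $(\partial_t+L)a=0$ off $O$. Since $(\partial_t+L)v^2=2\lambda\mathsf kv^2+|Vv|^2$, we also have
$$\int_0^T\!\!\int u\,|Va|^2\,d\mu\,dt\le1. \tag{5.5}$$

Choose a smooth $h:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\beta(u)=u\,h(N^{-1}\log u),\qquad\chi(x)=h(N^{-1}\log|x|).$$
The function $\chi\beta(u)$ vanishes on $O$ and equals $\chi$ at $t=0$. Differentiating $\int a\chi\beta(u)\,d\mu$ in time gives
$$\int a_0\chi\,d\mu=\int_0^T\!\!\int\big(\chi\beta\,La-u\,L(a\chi\beta')\big)\,d\mu\,dt .$$
Use (5.3), and integrate the terms containing $c$ by parts. The right side becomes the integral of
$$a\chi(u\beta'-\beta)g-a\beta\,c\cdot\nabla\chi+\tfrac12\big(\chi(u\beta'-\beta)\mathsf e-\beta V\chi\big)\cdot Va+\tfrac a2(Vu+\mathsf eu)\cdot(\beta'V\chi+\chi\beta''Vu).$$
We have $0\le\beta\le u$, $|\beta'|\le C$, and
$$|u\beta'-\beta|+u^2|\beta''|\le\frac{Cu}N,\qquad|V\chi|\le\frac{C\sqrt\alpha}N,\qquad|c\cdot\nabla\chi|\le\frac{C(\alpha+G^n)}N.$$
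So the integrand is at most
$$\frac CN\Big(u\big(|g|+\alpha+G^n+|Va|^2\big)+\frac{|Vu|^2}u\Big).$$
By (5.4) and (5.5), $\int a_0\chi\,d\mu\le C/N$, uniformly in $\lambda$.

A continuous path that meets $O$ spends positive time there. Letting $\lambda\to\infty$, we get
$$\mathbb P\big((t,X_t)\in O\text{ for some }t\big)\le C/N+\mu(|x|>e^N).$$
Choose $N$ so that this is at most $\delta$, and let $A_n$ be the complementary event. On $A_n$ we have $\sup_t|X_t|\le e^{2N}$. Moreover,
$$\mathbb P(A_n\cap\{X_t\in E\})\le e^{2N}\mu(E\cap B_{e^{2N}})\le K|E|. \qquad ∎$$

We now prove (b). Localize as in §5.1. The localized coefficients are bounded in $L^1_tBV\times L^2_tH^1$ and converge in $L^1\times L^2$. By Lemma 6, (5.1) and Theorem 2, $(X^n)$ is Cauchy in probability in $C([0,T];\mathbb R^d)$. Let $X$ be its limit, which is continuous and adapted.

*The limit is regular.* Along a subsequence, $1_{A_n}$ converges weakly in $L^2$ to some $\xi$ with $0\le\xi\le1$ and $\mathbb E\xi\ge1-\delta$. For $0\le\varphi\in C_c$ and all $t$, we obtain $\mathbb E[\xi\varphi(X_t)]\le K\int\varphi$. So $A=\{\xi\ge1/2\}$ satisfies (1.3) with $2\delta$ and $2K$.

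*The limit solves (1.1).* We claim that if $f^n\to f$ in $L^p([0,T]\times B_R)$ for every $R$, where $1\le p<\infty$, then
$$\int_0^T|f^n(t,X^n_t)-f(t,X_t)|^p\,dt\to0\quad\text{in probability}.$$
Work on $A_n\cap A\cap\{\sup_t|X_t|\le R\}$, with $R\ge K$. Replacing $f^n$ and $f$ by a continuous function $\tilde f$ costs, in expectation, at most $CK(\|f^n-\tilde f\|_p^p+\|f-\tilde f\|_p^p)$, with norms over $[0,T]\times B_R$. For $\tilde f$ the convergence is clear, and the claim follows.

Since $\sigma^n\to\sigma$ in $L^2_tH^1_{loc}$, we have $\bar b^n\to\bar b$ in $L^1_tL^1_{loc}$. Applying the claim to $\bar b^n$ with $p=1$ and to $\sigma^n$ with $p=2$ lets us pass to the limit in (1.1). Together with (a), this proves (b).

### 5.3. The density bound

Fix $R$, and multiply $b$ and $\sigma$ by a smooth cutoff equal to $1$ on $B_{R+3}$, keeping the same notation. This time we use the approximations
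$$\sigma^n=\sigma*\varrho_n,\qquad b^n=b*\varrho_n+\mathcal E_n,\qquad\mathcal E_n=P(\sigma^n,\nabla\sigma^n)-P(\sigma,\nabla\sigma)*\varrho_n .$$
They are chosen so that $L_n^*1=(L^*1)*\varrho_n\le\Lambda$ on $B_{R+2}$.

By bilinearity of $P$,
$$\mathcal E_n(x)=\int\varrho_n(x-y)\,P\big(\sigma^n(x)-\sigma(y),\nabla\sigma(y)\big)\,dy .$$
For $|h|\le1/n$ we have $\|\sigma^n-\sigma(\cdot-h)\|_2\le2n^{-1}\|\nabla\sigma\|_2$. Hence
$$n\|\mathcal E_n\|_1+\|\nabla\mathcal E_n\|_1\le C\|\nabla\sigma\|_2^2 .$$
So $b^n\to b$ in $L^1$, and $(b^n)$ is bounded in $L^1_tBV$.

Let $X^n$ solve the equation with these coefficients and $X_0^n=X_0$. Choose a smooth $\zeta$ with $1_{B_{R+1}}\le\zeta\le1_{B_{R+2}}$, and put $\mathsf k(s,x)=(1-\zeta(x))\,\|(L_{n,s}^*1-\Lambda(s))^+\|_\infty$. For $0\le\varphi\in C_c^\infty$ let
$$v_s(x)=\mathbb E\Big[\varphi(X_t^{n,s,x})\exp\Big(-\int_s^t\mathsf k(r,X_r^{n,s,x})\,dr\Big)\Big].$$
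This function has compact support, and
$$\frac d{ds}\int v_s\,dx=\int v_s\,(\mathsf k-L_n^*1)\,dx\ge-\Lambda(s)\int v_s\,dx.$$
Since $\mathsf k=0$ on $B_{R+1}$, it follows that
$$\mathbb E\Big[\varphi(X^n_t);\ \sup_{s\le t}|X^n_s|\le R+1\Big]\le K_0\int v_0\,dx\le K_0\,e^{\int_0^t\Lambda}\int\varphi\,dx . \tag{5.6}$$

Apply Theorem 2 to $X$ and $X^n$. Use the minimum of the stopping time in (5.1), the exit time of $X$ from $B_R$, and the exit time of $X^n$ from $B_{R+1}$. Letting $n\to\infty$ and then $\delta\to0$, we find that $X^n\to X$ uniformly in probability on $\{\sup_t|X_t|<R\}$. Passing to the limit in (5.6) and letting $R\to\infty$ gives the density bound.

Finally, (1.2) follows by taking $X_0$ uniform on larger and larger balls. This proves (c). ∎

## 6. Proof of Theorem 3

Choose $0<\beta<1/2$ with $p(1+\beta)<2$. In polar coordinates let
$$H_1+iH_2=r^{1-\beta}e^{2i\theta},\qquad\sigma_k=\nabla^\perp H_k,$$
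and set $\sigma(0)=\bar b(0)=0$. The fields $\sigma_k$ are divergence free, smooth away from $0$, and homogeneous of degree $-\beta$. They therefore lie in $W^{1,p}_{loc}$. Both $\sigma$ and $\bar b=\frac12\sum_kV_k\sigma_k$ are odd.

*A solution with bounded densities.* Let $\sigma^n_k=\nabla^\perp\big((1-\vartheta(n\,\cdot))H_k\big)$. These fields are smooth with bounded derivatives, are divergence free, and agree with $\sigma_k$ outside $B_{2/n}$. Uniformly in $n$,
$$|\sigma^n|\le C|x|^{-\beta},\qquad|\bar b^n|\le C|x|^{-1-2\beta}.$$
Their Stratonovich flows preserve Lebesgue measure. If $X^n_0$ is uniform on the unit disc, then $X_t^n$ has density at most $1$.

For $2/n\le\delta\le1$, split $\sigma^n$ and $\bar b^n$ using the factors $1-\vartheta(\cdot/\delta)$ and $\vartheta(\cdot/\delta)$. The outer parts are bounded, continuous and independent of $n$. By the density bound and Doob's inequality, the inner parts contribute to $X^n$ a process whose expected supremum is at most $C\delta^{1-2\beta}$. Hence the laws of $(X^n,W)$ are tight.

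Let $(X,W)$ be a limit point. Then $W$ is a Brownian motion for the filtration of $(X,W)$, and $X_t$ has density at most $1$. The integrals of the outer parts converge jointly in law with $(X^n,W)$, by the convergence theorem for stochastic integrals [KP]. The inner parts obey the same bound for $X$ as for $X^n$. Letting $\delta\to0$ shows that $X$ solves (1.1).

*This solution hits the origin.* Away from $0$, $L=\frac12\operatorname{div}(\mathbf a\nabla)$, where
$$\mathbf a=\sum_k\sigma_k\otimes\sigma_k=r^{-2\beta}\big(4\,e_r\otimes e_r+(1-\beta)^2e_\theta\otimes e_\theta\big).$$
Let $\tau_0$ be the first time $X$ hits $0$, and put $Y=|X|^{1+\beta}/(2+2\beta)$. Before $\tau_0$, Itô's formula gives
$$dY=d\widetilde W+\frac{1-\beta}{2(1+\beta)Y}\,dt$$
for a real Brownian motion $\widetilde W$. So $Y$ is a Bessel process of dimension $2/(1+\beta)<2$, and $\mathbb P(\tau_0<T)>0$.

*A second solution.* Put $\widehat X_t=X_t$ for $t\le\tau_0$, and $\widehat X_t=-X_t$ for $t>\tau_0$. Since the coefficients are odd, $\widehat X$ solves (1.1) with the same $W$ and the same initial value. Its densities are at most $2$. As $X_T\ne0$ almost surely, $\widehat X_T\ne X_T$ almost surely on $\{\tau_0<T\}$. ∎

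## References

[Al] G. Alberti, Rank one property for derivatives of functions with bounded variation, *Proc. Roy. Soc. Edinburgh A* 123 (1993), 239–274.

[Am] L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, *Invent. Math.* 158 (2004), 227–260.

[ACF] L. Ambrosio, M. Colombo, A. Figalli, Existence and uniqueness of maximal regular flows for non-smooth vector fields, arXiv:1406.3701.

[CJ] N. Champagnat, P.-E. Jabin, Strong solutions to stochastic differential equations with rough coefficients, *Ann. Probab.* 46 (2018); arXiv:1303.2611.

[CD] G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna–Lions flow, *J. Reine Angew. Math.* 616 (2008), 15–46.

[DL] R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989), 511–547.

[FLT] S. Fang, D. Luo, A. Thalmaier, Stochastic differential equations with coefficients in Sobolev spaces, *J. Funct. Anal.* 259 (2010), 1129–1168.

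[Gr] S. Grube, Strong solutions to degenerate SDEs and uniqueness for degenerate Fokker–Planck equations, arXiv:2409.17135.

[Ku] H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press, 1990.

[KP] T. G. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, *Ann. Probab.* 19 (1991), 1035–1070.

[LL] C. Le Bris, P.-L. Lions, Existence and uniqueness of solutions to Fokker–Planck type equations with irregular coefficients, *Comm. PDE* 33 (2008), 1272–1317.

[LiL] H. Li, D. Luo, Quasi-invariant flow generated by Stratonovich SDE with BV drift coefficients, arXiv:1007.0167.

[LM] H. Li, L. Mu, Well-posedness and quantitative stability for degenerate Fokker–Planck equations with rough coefficients, arXiv:2611.01894.

[Lu] D. Luo, Fokker–Planck type equations with Sobolev diffusion coefficients and BV drift coefficients, arXiv:1105.4672.

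[Na] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958), 931–954.

[Ng] Q.-H. Nguyen, Quantitative estimates for regular Lagrangian flows with BV vector fields, arXiv:1805.01182.

[Z0] X. Zhang, Stochastic flows of SDEs with irregular coefficients and stochastic transport equations, *Bull. Sci. Math.* 134 (2010), 340–378.

[Z] X. Zhang, Well-posedness and large deviation for degenerate SDEs with Sobolev coefficients, arXiv:1002.4297.
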